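\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\title{Finiteness of Teichm\"uller Curves in Strata with Few Multiple Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stratum of abelian differentials in genus $g$ contains only finitely many primitive Teichm\"uller curves whenever the orders of its multiple zeros add up to at most $\sqrt{g/12}$. This follows from a bound on the genus of primitive $\GL(2,\R)$ orbit closures with small rel.
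\end{abstract}

\maketitle

\section{Introduction}

The closure of a $\GL(2,\R)$ orbit in a stratum $\HH(k_1,\hdots,k_n)$ of abelian differentials is locally linear in period coordinates, by Eskin-Mirzakhani~\cite{EM} and Eskin-Mirzakhani-Mohammadi~\cite{EMM}. The closed orbits give Teichm\"uller curves. Such a curve is called primitive if its surfaces are not translation covers of surfaces of lower genus. Infinite families of primitive Teichm\"uller curves were found in a few strata of low genus by Calta~\cite{Calta}, McMullen~\cite{Mc03,McPrym}, McMullen-Mukamel-Wright~\cite{MMW}, and Eskin-McMullen-Mukamel-Wright~\cite{EMMW}. It is a basic problem to decide which strata contain infinitely many.

McMullen~\cite{McDec} showed that $\HH(1,1)$ contains only one. Apisa~\cite{Apisa-hyp,Apisa-rk1} showed that in genus at least three every orbit in a hyperelliptic component is closed, dense, or lies in a locus of covers, and deduced finiteness in those components. Recently Yang~\cite{Yang} proved finiteness in the principal strata, where all zeros are simple. These results concern a bounded number of components in each genus. We allow an arbitrary pattern of multiple zeros, provided that it is small compared with the genus. Define the \emph{multiple order} of $\HH(k_1,\hdots,k_n)$ to be
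\[ d := \sum_{k_i \geq 2} k_i. \]

\begin{thm}\label{T1}
A stratum of genus $g \geq 2$ and multiple order $d$ with $g \geq 12d^2$ contains only finitely many primitive Teichm\"uller curves.
\end{thm}

The case $d=0$ is due to Yang. The theorem applies, for instance, to $\HH(2,1^{2g-4})$ for $g \geq 48$, and to every stratum of a fixed codimension in the Hodge bundle once the genus is large. No hypothesis is made on the trace field.

By Eskin-Filip-Wright~\cite{EFW}, infinite families of nonarithmetic Teichm\"uller curves come from orbit closures of rank two with no rel. These lie far below the range of the rank classifications of Mirzakhani-Wright~\cite{MW} and Apisa-Wright~\cite{AW-high}. Theorem~\ref{T1} is deduced from the following bound, in which an orbit closure is called primitive if its surfaces with dense orbit are not translation covers of surfaces of lower genus.

\begin{thm}\label{T2}
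Let $\M$ be a primitive orbit closure of rank $r \geq 2$ and rel at most $r-2$ in a stratum of genus $g$ and multiple order $d$. Then
\[ g < 2r(2r-1)\,d^2. \]
\end{thm}

This also gives a finiteness statement across all genera, with no primitivity hypothesis.

\begin{thm}\label{T3}
Fix $d$. Among the orbit closures with no rel in all strata of multiple order at most $d$, in all genera together, only finitely many are not closed orbits. In particular, all but finitely many of these strata contain only finitely many nonarithmetic Teichm\"uller curves.
\end{thm}

These results do not settle the problem in every stratum. They say nothing when $d$ is comparable to $g$, and they do not classify orbit closures with large rel.

The proof uses the fact, due to Filip~\cite{Fi1,Fi2}, that an orbit closure of rank at least two contains deformations of $\omega$ in the direction of a second holomorphic one-form. Yang~\cite{Yang} used the deformations of this kind that fix the Riemann surface, and we use two of his inequalities. In rank two with no rel the Riemann surface is forced to move. We show that its motion is concentrated at the multiple zeros. Applying a Picard-Fuchs operator to the abelian integral $\int\omega$, a device that goes back to Manin~\cite{Manin}, then produces meromorphic functions whose degrees are bounded in terms of $r$ and $d$. These functions generate the function field, and so the genus is bounded.

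\section{Background}\label{S:Background}

Let $\M$ be an orbit closure and let $(X,\omega)\in\M$ have zero set $\Sigma$. The tangent space $T_{(X,\omega)}\M$ is a subspace of $H^1(X,\Sigma;\C)$. Let $p$ be the projection to $H^1(X;\C)$ and put $V = p(T\M)$. The rank of $\M$ is $\frac12\dim V$ and its rel is $\dim(T\M\cap\ker p)$. An orbit closure of rank one with no rel is a closed orbit.

In this section and the next we use the following notation.

\begin{ass}\label{A1}
$\M$ is an orbit closure of rank $r\geq 2$ in a stratum $\HH(k_1,\hdots,k_n)$ of genus $g$ and multiple order $d$, with all $k_i \geq 1$. We fix a small ball $U$ in an orbifold chart of a smooth branch of $\M$. Over $U$ there is a holomorphic family of Riemann surfaces, the zeros $z_1,\hdots,z_n$ of $\omega$ are holomorphic sections, and the cohomology groups of all fibers are identified. In particular $V$ is a fixed vector space. Let $V^{1,0} := V\cap H^{1,0}(X)$.
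\end{ass}

\begin{lemma}[Filip~\cite{Fi1,Fi2}; see also~{\cite[Section 2]{Yang}}]\label{L:Filip}
The spaces $V^{1,0}$ form a holomorphic vector bundle of rank $r$ on $U$. If $\alpha\in V^{1,0}$, then the class of $\alpha$ in $H^1(X,\Sigma;\C)$ belongs to $T_{(X,\omega)}\M$.
\end{lemma}

\begin{lemma}[Yang~{\cite[Theorem 1.1 and Section 2]{Yang}}]\label{L:Yang}
Let $s$ be the rel of $\M$. Then $r\leq s+1+\sum_i(k_i-1)$, and every fiber of the forgetful map $\M\to\M_g$ has dimension at most $s+1$.
\end{lemma}

\begin{lemma}[Eskin-Filip-Wright~{\cite[Theorem 1.5]{EFW}}]\label{L:EFW}
A stratum contains only finitely many orbit closures of rank at least two. All but finitely many of its nonarithmetic closed orbits have codimension two in an orbit closure of rank two.
\end{lemma}

We also need the standard facts about covers; see~\cite[Section 4]{Apisa-hyp} and~\cite{AW-marked}. A point of a surface with dense orbit is \emph{periodic} if marking it does not increase the dimension of the orbit closure.

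\begin{lemma}\label{L:covers}
Suppose that $(X,\omega)$ has dense orbit in $\M$ and that $(X,\omega)\to(Y,\eta)$ is a translation cover. Then every surface in $\M$ is a translation cover of a surface with the same genus as $Y$. The orbit closure $\N$ of $(Y,\eta)$ has rank $r$, and the orbit closure of $(Y,\eta)$ with the branch values marked has the same dimension as $\M$.
\end{lemma}

It is a consequence of~\cite{EFW}, explained in~\cite{AW-marked}, that the number of periodic points on a surface with dense orbit in an orbit closure $\N$ of rank at least two is finite and bounded in terms of $\N$.

\begin{defn}\label{D:general}
A point of $U$ is \emph{general} if its orbit is dense in $\M$ and if every endomorphism of $H^1(X;\Q)$ that preserves $H^{1,0}$ at this point preserves $H^{1,0}$ at all points of $U$.
\end{defn}

There are countably many orbit closures~\cite{EMM} and countably many rational endomorphisms. So the points that are not general lie in a countable union of proper analytic subsets of $U$. We enlarge the set of non-general points to be equal to this union. Then general points are dense, and if a holomorphic disk in $U$ contains one general point, all but countably many of its points are general.

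The next lemma is an application of the equality case of an inequality of Forni~\cite{Forni}.

\begin{lemma}\label{L:projector}
Let $(X,\omega)\in U$ be general, let $f:X\to Y$ be a holomorphic map of degree $N$ to a compact Riemann surface, and let $P=\frac1N f^*f_*$. Then $P\omega=0$ or $P\omega=\omega$.
\end{lemma}

\begin{proof}
The map $P$ is a rational idempotent of $H^1(X)$ that is self-adjoint for the cup product and preserves $H^{1,0}(X)$. Since the point is general, $P$ preserves $H^{1,0}$ throughout $U$. For holomorphic one-forms $\beta$ and $\beta'$ put
\[ B(\beta,\beta')=\int_X \frac{\beta}{\omega}\,\frac{\beta'}{\omega}\,|\omega|^2, \]
where $|\omega|^2$ is the flat area form. The class of $\bar\omega$ is tangent to $U$ and corresponds to the Beltrami differential $\bar\omega/\omega$. By the variational formula for the period matrix, $B(\beta,\beta')$ is therefore a constant multiple of the cup product of $\beta'$ with the derivative in this direction of an extension of $\beta$ to a section of $H^{1,0}$. Since $P$ is constant and self-adjoint, $B(P\beta,\beta')=B(\beta,P\beta')$.

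Let $\eta=P\omega$ and $\varphi=\eta/\omega$. Then $B(\eta,\eta)=B(\eta,\omega)$, and $B(\eta,\omega)$ is the Hodge inner product of $\eta$ and $\omega$. As $P$ is an orthogonal projection for this inner product,
\[ \int_X\varphi^2\,|\omega|^2=\int_X|\varphi|^2\,|\omega|^2. \]
Hence the meromorphic function $\varphi^2$ is real, and so $\varphi$ is constant. Thus $\omega$ is an eigenvector of the idempotent $P$.
\end{proof}

Finally, we recall the Castelnuovo-Severi inequality~\cite[Theorem 3.11.3]{St}. Suppose that the function field of a curve of genus $g$ is generated by a subfield of genus $g'$ and index $e$ together with a function of degree $b \geq 1$. Then
\begin{equation}\label{E:CS}
g\leq eg'+(e-1)(b-1).
\end{equation}

\section{A Vector Field with Few Poles}

We keep Assumption~\ref{A1} and add the following.

\begin{ass}\label{A2}
$\M$ is primitive, and $\alpha$ is a holomorphic section of $V^{1,0}$ near a general point of $U$. By Lemma~\ref{L:Filip}, the relative class of $\alpha$ is a holomorphic vector field on $\M$ near that point. Let $(X_t,\omega_t)$, for $t$ in a small disk $\Delta$, be its integral curve through the general point, so that
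\begin{equation}\label{E:flow}
\frac{d}{dt}\int_\gamma\omega_t=\int_\gamma\alpha_t\qquad\text{for all }\gamma\in H_1(X,\Sigma;\mathbb{Z}).
\end{equation}
Let $\X\to\Delta$ be the corresponding family of Riemann surfaces.
\end{ass}

On the universal cover of $\X$ define the abelian integrals
\[ F=\int_{z_1(t)}\omega_t\qquad\text{and}\qquad G=\int_{z_1(t)}\alpha_t. \]
Away from the zeros, $(t,F)$ is a system of local coordinates on $\X$.

\begin{defn}\label{D:D}
Let $\D$ be the vector field on the complement of the zeros determined by
\[ \D t=1\qquad\text{and}\qquad \D F=G. \]
A deck transformation adds a period $\pi(t)$ to $F$, and by~\eqref{E:flow} it adds $\pi'(t)$ to $G$. Hence $\D$ is well defined on $\X$.
\end{defn}

Let $Z=\sum_{k_i\geq2}k_iz_i$. This divisor has degree $d$ on each fiber.

\begin{lemma}\label{L:poles}
Near $z_i$ there are coordinates $(t,u)$ on $\X$ with $z_i=\{u=0\}$ in which
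\begin{equation}\label{E:local}
\D=\frac{\partial}{\partial t}+\frac{G_i}{(k_i+1)\,u^{k_i}}\,\frac{\partial}{\partial u},\qquad\text{where}\quad G_i=\int_{z_i(t)}\alpha_t.
\end{equation}
In particular, $\D$ is holomorphic at the simple zeros. If $\varphi$ is a meromorphic function with poles bounded by $jZ$, where $j\geq0$, then the poles of $\D\varphi$ are bounded by $(j+1)Z$.
\end{lemma}

\begin{proof}
Let $F_i=\int_{z_i(t)}\omega_t$ near $z_i$, and choose $u$ so that $F_i=u^{k_i+1}$. We have $F=F_i+q(t)$, where $q(t)$ is a relative period of $\omega_t$. By~\eqref{E:flow}, $G=G_i+q'(t)$. Therefore $\D F_i=G_i$, which is~\eqref{E:local}.

The function $G_i$ vanishes at $u=0$, so the coefficient of $\partial/\partial u$ has a pole of order at most $k_i-1$. It is therefore holomorphic when $k_i=1$. In general, $\D$ increases the order of a pole at $z_i$ by at most $k_i$.
\end{proof}

\begin{rem}
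Lemma~\ref{L:poles} is the only place where simple zeros are distinguished from multiple ones. It says that, away from the multiple zeros, the flow of $\D$ identifies nearby fibers holomorphically.
\end{rem}

We now set up some algebra. Let $k_0$ and $K$ be the fields of meromorphic functions on $\Delta$ and $\X$. Then $K$ is a function field in one variable over $k_0$, and $\D$ is a derivation of $K$ extending $d/dt$. Let $L\subseteq K$ be a subfield that contains $k_0$ and a function that is nonconstant on fibers. For $t$ outside a countable set, $L$ specializes to a map $X_t\to Y_t$ of degree $[K:L]$.

Let $\Omega$ be the one-dimensional $K$-vector space of meromorphic one-forms along the fibers, and let $\mathrm{d}:K\to\Omega$ be the differential along the fibers. Since $\D t=1$, the Lie derivative along $\D$ acts on $\Omega$. It commutes with $\mathrm{d}$, and we denote it by $\D$ too. If $\beta\in\Omega$ is holomorphic, then the periods of $\D\beta$ are the derivatives in $t$ of the periods of $\beta$.

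The argument splits into two cases according to how $V^{1,0}$ vanishes at the zeros.

\begin{defn}\label{D:m}
Let $m_i$ be the minimum of $1+\ord_{z_i}\beta$ over all points of $U$ and all nonzero $\beta\in V^{1,0}$. Thus $m_i$ is the least order to which a local primitive of a form in $V^{1,0}$, based at $z_i$, can vanish. It is attained over a dense open subset of $U$.
\end{defn}

\begin{prop}\label{P:main}
If $2m_i<k_i+1$ for some $i$, then $g<2r(2r-1)d^2$.
\end{prop}

\begin{proof}
Choose the general point and the section $\alpha$ in Assumption~\ref{A2} so that $G_i$ vanishes at $z_i$ to order exactly $m_i$. After shrinking $\Delta$, this holds for all $t$. Since $m_i<k_i+1$, the forms $\omega_t$ and $\alpha_t$ are linearly independent.

\medskip
\noindent\textbf{Step 1: There is $H\in K$, nonconstant on fibers, such that $\D^jH$ has degree at most $(2r-1+j)d$ on fibers for all $j\geq0$}

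Let $v(t)\in V$ be the cohomology class of $\omega_t$. Since $\dim V=2r$, there is a relation
\[ \sum_{j=0}^{\ell}c_j(t)\,v^{(j)}(t)=0\qquad\text{with } c_j\in k_0,\quad c_\ell\neq0,\quad \ell\leq2r. \]
The classes $v$ and $v'=[\alpha_t]$ are independent, so $\ell\geq2$. Define
\[ H:=\sum_{j=0}^{\ell}c_j\,\D^jF. \]
The deck transformation associated to a loop $\gamma$ adds $v^{(j)}(t)(\gamma)$ to $\D^jF$. Therefore $H$ is single valued, that is, $H\in K$. Moreover,
\begin{equation}\label{E:dH}
\mathrm{d}H=\sum_{j=0}^{\ell}c_j\,\D^j\omega.
\end{equation}
Both $F$ and $\D F=G$ are holomorphic. By Lemma~\ref{L:poles}, the poles of $\D^jF$ are bounded by $(j-1)Z$ for $j\geq1$. Hence, on a general fiber, the poles of $\D^jH$ are bounded by $(2r-1+j)Z$. This gives the bound on degrees.

It remains to see that $H$ is nonconstant. In~\eqref{E:local}, the coefficient of $\partial/\partial u$ is a unit times $u^{m_i-k_i}$. So $\D^2F=\D G$ has a pole at $z_i$ of order exactly $k_i+1-2m_i>0$. Each further application of $\D$ increases the order of this pole by exactly $k_i+1-m_i>0$. As $\ell\geq2$, the term $c_\ell\D^\ell F$ has a pole of higher order than every other term of $H$. Thus $H$ has a pole on a general fiber.

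\medskip
\noindent\textbf{Step 2: The functions $H,\D H,\D^2H,\hdots$ generate $K$ over $k_0$}

Let $L$ be the field that they generate and let $N=[K:L]$. The derivation $\D$ preserves $L$, so it commutes with $\Tr_{K/L}$. Define $P:\Omega\to\Omega$ by
\[ P(\varphi\,\mathrm{d}H)=\tfrac1N\Tr_{K/L}(\varphi)\,\mathrm{d}H. \]
We have $\D(\mathrm{d}H)=\mathrm{d}(\D H)\in L\cdot\mathrm{d}H$, and therefore $P$ commutes with $\D$.

If $P\omega$ were zero, then applying $P$ to~\eqref{E:dH} would give $\mathrm{d}H=0$, contrary to Step 1. So $P\omega\neq0$. Choose $t$ so that $(X_t,\omega_t)$ is general, $L$ specializes to a map $f:X_t\to Y_t$ of degree $N$, and $P\omega$ is nonzero on $X_t$. These conditions exclude only countably many $t$. On $X_t$ the operator $P$ is $\frac1Nf^*f_*$, so Lemma~\ref{L:projector} gives
\[ \omega_t=f^*\left(\tfrac1Nf_*\omega_t\right). \]
Hence $f$ is a translation cover. Since $(X_t,\omega_t)$ has dense orbit, $g \geq 2$, and $\M$ is primitive, $N=1$.

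\medskip
\noindent\textbf{Step 3: The genus is less than $2r(2r-1)d^2$}

Let $L_j=k_0(H,\D H,\hdots,\D^jH)$. If $L_j=L_{j+1}$, then $\D$ preserves $L_j$, and so $L_j=K$ by Step 2. Therefore there is a strictly increasing chain
\[ L_0\subsetneq L_1\subsetneq\hdots\subsetneq L_J=K. \]
Let $g_j$ be the genus of $L_j$, let $e_j=[L_j:L_{j-1}]\geq2$, and let $a_j=[L_j:L_0]$. Then $g_0=0$, $a_j\geq2^j$, and $h:=a_J$ is the degree of $H$. By Step 1, $h\leq(2r-1)d$.

Since $[K:L_j]=h/a_j$, the degree of $\D^jH$ as an element of $L_j$ is at most $(2r-1+j)\,d\,a_j/h$. Apply~\eqref{E:CS} on a general fiber to $L_j=L_{j-1}(\D^jH)$ and divide by $a_j$. This gives
\[ \frac{g_j}{a_j}\leq\frac{g_{j-1}}{a_{j-1}}+(e_j-1)(2r-1+j)\,\frac{d}{h}. \]
For $j\geq1$ we have $2r-1+j\leq2r\cdot2^{j-1}\leq2r\,a_{j-1}$, and $(e_j-1)a_{j-1}=a_j-a_{j-1}$. Summing over $j$,
\[ \frac gh\leq\frac{2rd}{h}\sum_{j=1}^J(a_j-a_{j-1})=\frac{2rd\,(h-1)}{h}. \]
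Thus $g\leq2rd(h-1)<2r(2r-1)d^2$.
\end{proof}

\begin{rem}
In the stratum $\HH(2)$ we have $r=2$, $d=2$, and $m_1=1$. The functions $\D^2F$, $\D^3F$, and $\D^4F$ have poles of orders $1$, $3$, and $5$ at the Weierstrass point where $\omega$ vanishes. When $\ell=4$, the functions $H$ and $\D H$ have poles of the coprime orders $5$ and $7$ there, so they already generate $K$.
\end{rem}

\begin{prop}\label{P:pencil}
If $2m_i\geq k_i+1$ for all $i$, then the forgetful map $\M\to\M_g$ has fibers of dimension at least $r$.
\end{prop}

\begin{proof}
Let $\alpha$ and the general point in Assumption~\ref{A2} be arbitrary. We will show that the isomorphism class of $X_t$ does not depend on $t$.

\medskip
\noindent\textbf{Step 1: Along $\Delta$, the bundle $V^{1,0}$ has a basis of sections annihilated by $\D$}

Let $\beta$ be a holomorphic section of $V^{1,0}$ along $\Delta$. Its local primitive based at $z_i$ vanishes to order at least $m_i$, and so does $G_i$. Apply $\D$ to this primitive. By~\eqref{E:local}, the term involving $\partial/\partial u$ has order at least $2m_i-k_i-1\geq0$. Hence $\D\beta$ is holomorphic on every fiber.

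The cohomology class of $\D\beta$ is the derivative of the class of $\beta$, so it lies in $V$. Therefore $\D\beta\in V^{1,0}$. This shows that $V^{1,0}$ is a constant subspace of $V$ along $\Delta$. Let $\beta_1,\hdots,\beta_r$ be sections whose cohomology classes are constant and form a basis. Each $\D\beta_a$ is a holomorphic one-form with zero periods, so $\D\beta_a=0$.

\medskip
\noindent\textbf{Step 2: The family $\X$ is isotrivial}

Since $r\geq2$, the function $\varphi=\beta_2/\beta_1$ is defined and nonconstant on fibers. Let $L$ be generated over $k_0$ by the $r$ functions
\[ \beta_2/\beta_1,\ \hdots,\ \beta_r/\beta_1,\qquad\mathrm{d}\varphi/\beta_1. \]
All of them are annihilated by $\D$. Each $\beta_a$ lies in $L\cdot\mathrm{d}\varphi$, and hence so does $\omega$. The maps $X_t\to Y_t$ determined by $L$ are therefore translation covers. As $\M$ is primitive, $L=K$.

It follows that, for $t$ outside a countable set, these $r$ functions map $X_t$ birationally onto a curve in $\C^r$. The functions are constant along the flow lines of $\D$. So, for nearby values of $t$, the image curves share an open subset and hence coincide. Thus the holomorphic map $\Delta\to\M_g$ is constant.

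\medskip
Every $\alpha\in V^{1,0}$ at a general point extends to a section. So the derivative of the forgetful map vanishes on the $r$-dimensional space of relative classes of forms in $V^{1,0}$ at every general point. General points are dense in $U$, and the claim follows from the constant rank theorem.
\end{proof}

\section{Proofs of Theorems~\ref{T1},~\ref{T2}, and~\ref{T3}}

\begin{proof}[Proof of Theorem~\ref{T2}]
Since the rel of $\M$ is at most $r-2$, Lemma~\ref{L:Yang} shows that the fibers of $\M\to\M_g$ have dimension at most $r-1$. By Proposition~\ref{P:pencil}, there is a zero with $2m_i<k_i+1$. Proposition~\ref{P:main} now gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose that the stratum contains infinitely many primitive Teichm\"uller curves. Arithmetic Teichm\"uller curves consist of torus covers, so these curves are nonarithmetic. By Lemma~\ref{L:EFW}, one of the corresponding closed orbits has codimension two in an orbit closure $\M$ of rank two. Then $\M$ has dimension four, so it has no rel.

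If $\M$ were not primitive, then by Lemma~\ref{L:covers} all of its surfaces would cover surfaces of lower genus. This is impossible, since $\M$ contains a primitive closed orbit. Theorem~\ref{T2} with $r=2$ therefore gives $g<12d^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $\M$ be an orbit closure with no rel that is not a closed orbit, in a stratum of multiple order at most $d$. Its rank $r$ is at least two. Let $(X,\omega)\in\M$ have dense orbit, and let $f:(X,\omega)\to(Y,\eta)$ be a translation cover, possibly the identity, with the genus of $Y$ as small as possible. By Lemma~\ref{L:covers}, the orbit closure $\N$ of $(Y,\eta)$ has rank $r$ and dimension at most $\dim\M=2r$. So $\N$ has no rel, and every branch value of $f$ is a zero or a periodic point. By the choice of $Y$, $\N$ is primitive.

\medskip
\noindent\textbf{Step 1: There are finitely many possibilities for $\N$, and $\deg f\leq d/2$}

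Let $d'$ be the multiple order of the stratum containing $\N$. A point of ramification index $e$ over a zero of order $k$ is a zero of order $e(k+1)-1\geq ek$. Summing over the preimages of the multiple zeros of $\eta$ gives
\[ d'\cdot\deg f\leq d. \]
Theorem~\ref{T2} shows that $d'\neq0$. Hence $d'\geq2$ and $\deg f\leq d/2$. Since $\eta$ has a multiple zero, Lemma~\ref{L:Yang} gives $r\leq d'$. By Theorem~\ref{T2} again, the genus of $Y$ is less than $4d^4$. Lemma~\ref{L:EFW} now leaves finitely many possibilities for $\N$.

\medskip
\noindent\textbf{Step 2: There are finitely many possibilities for $\M$}

By Step 1, the number of zeros and periodic points of $(Y,\eta)$ is bounded in terms of $d$. So the number of branch values of $f$ is bounded, as are the degree of $f$ and the genus of $Y$. By the Riemann-Hurwitz formula, the genus of $X$ is bounded in terms of $d$. Thus $\M$ lies in one of finitely many strata, and Lemma~\ref{L:EFW} gives the first claim.

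\medskip
As in the proof of Theorem~\ref{T1}, a stratum with infinitely many nonarithmetic Teichm\"uller curves contains an orbit closure of rank two with no rel. So the second claim follows from the first.
\end{proof}

\end{document}
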